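\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Mat}{\operatorname{M}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\fk}{\operatorname{det}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title{On the determinant conjecture for torsion-free hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
L\"uck's determinant conjecture predicts that a matrix over the integral group
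ring $\Z[G]$ has Fuglede--Kadison determinant at least $1$. This is the
arithmetic hypothesis of the approximation theorems through which the strong
and the center-valued Atiyah conjecture are passed from quotients of a group
to the group itself.

We show that the determinant conjecture fails for torsion-free hyperbolic
groups. Our groups have a finite $2$-dimensional classifying complex, and our
matrices are positive and invertible over the reduced group $C^*$-algebra.

We deduce that the conjecture fails for fundamental groups of closed aspherical
manifolds, and for some hyperbolic quotient of every non-elementary
torsion-free hyperbolic group. Over our groups, the determinants of integral
matrices of one fixed size are dense in $(0,\infty)$.
\end{abstract}

\section{Introduction}

The $L^2$-Betti numbers of a finite free $G$-CW-complex are computed from the
von Neumann dimensions of kernels of matrices over $\Z[G]$. The strong Atiyah
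conjecture predicts which values occur. Its center-valued refinement was
introduced by Knebusch, Linnell and Schick \cite{KLS}. Outside Linnell's class
$\mathfrak C$, they prove it by approximation: the conjecture is known for a
sequence of quotients $G/G_i$, the dimensions over these quotients converge,
and the predicted set of values is discrete. This covers, for instance,
cubulated hyperbolic groups.

Convergence is the delicate step, because small positive spectrum over the
quotients might turn into kernel in the limit. Since L\"uck's theorem
\cite{Lueck94}, this has been excluded by a determinant estimate. For finite
groups the estimate says that the product of the non-zero eigenvalues of a
positive integral matrix is at least $1$.

\begin{definition}\label{def:det}
Let $A\in\Mat_n(\C[G])$ act on $l^2(G)^n$ by left multiplication, and assume
that this operator is positive. Its \emph{spectral measure}, of total mass $n$,
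is $\mu_A(S)=\tr_G(1_S(A))$. Its \emph{Fuglede--Kadison determinant} is
\[
 \fk_G(A)=\exp\int_{(0,\infty)}\log\lambda\;d\mu_A(\lambda).
\]
We say that $G$ satisfies the \emph{determinant conjecture} if
$\fk_G(B^*B)\ge1$ for every rectangular matrix $B$ over $\Z[G]$.
\end{definition}

This is \cite[Conjecture 13.2]{Lueck02}; see also \cite{Schick}. The
\emph{determinant bound property} of \cite[Definition 3.1]{DLMSY} extends it to
algebraic coefficients and contains it as a special case. That property is the
hypothesis of the approximation results \cite[Theorem 2.6 and Proposition
4.4]{KLS}. The determinant conjecture holds for sofic groups \cite{ES}, and so
for every residually finite hyperbolic group.

For arbitrary groups it was recently disproved by OpenAI \cite{OAIdet}. The
group there is finitely generated, and the matrix is invertible over $\Q[G]$.
Over a torsion-free hyperbolic group no example of this kind exists: we show in
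Proposition \ref{prop:FJ} that the determinant of such a matrix is a positive
integer. Our main result is that the conjecture fails for these groups
nevertheless.

\begin{theorem}\label{theo:main}
For every sufficiently large prime $p$ there are
\begin{itemize}
\item a torsion-free hyperbolic group $G$, which is the fundamental group of a
finite, $2$-dimensional, locally $\mathrm{CAT}(-1)$ complex, and
\item a matrix $B$ over $\Z[G]$, with $n\ge1$ columns,
\end{itemize}
such that $A=B^*B\in\Mat_n(\Z[G])$ is invertible in $\Mat_n(C^*_r(G))$ and
\[
 0<\fk_G(A)\le p^{-n/2}.
\]
More precisely, $\norm A\le p^{41}$ and $\mu_A\bigl((0,1/p]\bigr)\ge0.99\,n$.
\end{theorem}

Since $A$ is invertible, the failure does not depend on how kernels are treated
in Definition \ref{def:det}, nor on a divergent integral. The example is
inherited by many other groups.

\begin{theorem}\label{theo:cons}
Let $G$ and $n$ be as in Theorem \ref{theo:main}.
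\begin{enumerate}
\item\label{it:chain} Let $\Gamma$ contain $G$, and let
$\Gamma_1\ge\Gamma_2\ge\cdots$ be normal subgroups of $\Gamma$ with trivial
intersection. Then $\Gamma$, and $\Gamma/\Gamma_i$ for all large $i$, violate
the determinant conjecture. In particular, no such chain satisfies the
hypotheses of \cite[Theorem 2.6 or Proposition 4.4]{KLS}.
\item\label{it:dense} The determinants of those positive matrices in
$\Mat_{n+1}(\Z[G])$ which are invertible over $C^*_r(G)$ are dense in
$(0,\infty)$.
\item\label{it:quot} Every non-elementary torsion-free hyperbolic group has a
torsion-free hyperbolic quotient which violates the determinant conjecture.
\item\label{it:mfd} There is a closed aspherical manifold whose fundamental
group violates the determinant conjecture.
\end{enumerate}
\end{theorem}

By \ref{it:dense}, there is no gap above $1$ in the set of determinants over
$G$. So the generalized Lehmer problem of \cite{Lehmer}, for matrices, has a
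negative answer for this torsion-free hyperbolic group.

\begin{remark}
We state plainly what is not proved. We decide neither the strong nor the
center-valued Atiyah conjecture for our groups, and we do not settle the
question in \cite{KLS} about finite extensions of congruence subgroups. Theorem
\ref{theo:cons} refutes the hypothesis of the approximation theorems, not their
conclusion. It shows that the method of \cite{KLS} cannot reach all
torsion-free hyperbolic groups.
\end{remark}

\begin{question}
Does the approximation theorem for $L^2$-Betti numbers hold without the
determinant bound property, at least for hyperbolic groups?
\end{question}

The groups are not new in kind. Marked affine lines over a finite field,
triangle relations which turn sums of matrices into outer products, and the
interpolation identity of Lemma \ref{lem:interp} come from OpenAI's hyperbolic
group that is not residually finite \cite{OAIhyp}. Mghirbi and Douglas
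\cite{MD} use these ingredients, with two blocks at each point and a free
subgroup for each line, to obstruct embeddings into division rings of
characteristic $p$. We follow their outline and prove everything we need.
To my knowledge, the idea of deriving a small determinant from an identity
which holds only in positive characteristic goes back to \cite{OAIdet}.

What is added here is the passage to $l^2(G)$. We use rectangular line
matrices, which are incidence operators of biregular trees and hence bounded
below. Modulo $p$, their direct sum $Y$ agrees with a matrix of small rank. We
lift this congruence to $\Z$ and divide by $p$. The resulting integral matrix
equals $Y/p$ on $99\%$ of the space. Its norm is at most a power of $p$ whose
exponent does not depend on the size of the line matrices, so the remaining
$1\%$ cannot compensate. Section \ref{sec:prelim} collects three standard
tools, Section \ref{sec:constr} proves Theorem \ref{theo:main}, and Section
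\ref{sec:cons} proves Theorem \ref{theo:cons}.

\section{Preliminaries on spectral measures and triangle complexes}
\label{sec:prelim}

\subsubsection*{Small spectrum}

Matrices act on columns from the left. Their kernels and spectral subspaces are
Hilbert modules for the right action of $G$.

\begin{lemma}\label{lem:minmax}
Let $A\in\Mat_n(\C[G])$ be positive. Let $V\subset l^2(G)^n$ be a Hilbert
submodule with $\langle A\xi,\xi\rangle\le t\norm\xi^2$ for all $\xi\in V$.
Then $\mu_A([0,t])\ge\dim_G V$.
\end{lemma}

\begin{proof}
A non-zero vector in the kernel of $1_{[0,t]}(A)$ satisfies
$\langle A\xi,\xi\rangle>t\norm\xi^2$. Hence this equivariant projection is
injective on $V$, and its image has dimension at least $\dim_GV$.
\end{proof}

\subsubsection*{Biregular forests}

\begin{lemma}\label{lem:forest}
Consider a forest with bipartition $P\sqcup Q$ in which every vertex of $P$ has
degree $R\ge1$ and every vertex of $Q$ has degree $r$. Let
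$Y\colon l^2(P)\to l^2(Q)$ send $\delta_x$ to $\sum_{y\sim x}\delta_y$. Then
\[
 (\sqrt{R-1}-\sqrt r)\,\norm\xi\le\norm{Y\xi}\le\sqrt{Rr}\,\norm\xi .
\]
\end{lemma}

\begin{proof}
The upper bound follows from the Cauchy--Schwarz inequality. For the lower
bound, choose a root in $Q$ for each component. Write $Y=Y_1+Y_2$, where $Y_1$
sends a vertex to the sum of its $R-1$ children and $Y_2$ sends it to its
parent. Different vertices have disjoint sets of children, so
$\norm{Y_1\xi}=\sqrt{R-1}\,\norm\xi$. A vertex of $Q$ has at most $r$ children,
so $\norm{Y_2}\le\sqrt r$.
\end{proof}

\subsubsection*{The link condition}

We use the following facts from \cite[Chapters I.5, I.7, II.4, II.5 and
III.H]{BH}.

\begin{theorem}\label{theo:link}
Let $X$ be a finite connected complex obtained by gluing hyperbolic triangles
and segments isometrically along faces. Give each edge of a vertex link the
length of the corresponding angle. Assume that every embedded loop in every
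vertex link has length at least $2\pi$. Then $X$ is locally
$\mathrm{CAT}(-1)$ and aspherical, and $\pi_1(X)$ is torsion-free and
hyperbolic.

Moreover, consider a closed edge path of positive length. If its incoming and
outgoing directions have distance at least $\pi$ in the link at every
intermediate vertex, then it is not null-homotopic.
\end{theorem}

The last assertion holds because such a path is a local geodesic, and so lifts
to a geodesic in the universal covering.

\section{Construction of the groups and the matrices}\label{sec:constr}

We fix the constants
\[
 c=\frac1{4\cdot18^9},\qquad r=\frac{300}c,\qquad R=r+2 .
\]
They do not depend on the prime $p$. Throughout, $p$ is assumed to be large in
terms of these constants. Put
\[
 m=p^9,\qquad s=\Bigl\lfloor\frac{p-2}{18}\Bigr\rfloor,\qquad
 S=\{0,1,\dots,s\}^9\subset\F_p^9 .
\]
Since $s+1\ge(p-1)/18$, we have $2cm\le|S|\le m$.

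\subsubsection*{Lines and points}

A \emph{punctured line at $y$} is an affine line of $\F_p^9$ through $y$, with
the point $y$ removed. Given $I\subset S$ and a punctured line $\ell_y$ at each
$y\in I$, set
\[
 I(x)=\{y\in I\mid x\in\ell_y\}\qquad(x\in\F_p^9).
\]
The \emph{incidence graph} has as vertex set the disjoint union of $I$ and
$\F_p^9$, and joins $y$ to $x$ if $y\in I(x)$. We call $x$ \emph{good} if
$|I(x)|\ge3R^2$, and \emph{bad} otherwise.

\begin{lemma}\label{lem:lines}
One can choose $I$ and the $\ell_y$ such that
\begin{enumerate}
\item $N:=|I|\ge cm$;
\item the incidence graph has no cycle of length less than $10$;
\item at most $m/r$ points are bad.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $y\in S$ choose $\ell_y$ uniformly and independently. Each punctured
line at $y$ is chosen with probability $q=(p-1)/(m-1)\le p^{-8}$. This is also
the probability that $\ell_y$ contains a given point $x\ne y$.

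A cycle of length $2k$ consists of distinct points $x_1,\dots,x_k$ and distinct
$y_1,\dots,y_k\in S$ with $x_j,x_{j+1}\in\ell_{y_j}$, indices modulo $k$. Once
the $x_j$ are given, $y_j$ must lie on the affine line through $x_j$ and
$x_{j+1}$, and $\ell_{y_j}$ is determined. The expected number of such cycles
is therefore at most $(mpq)^k\le p^{2k}$. By Markov's inequality, with
probability at least $2/3$ there are at most $9p^8$ cycles with $2\le k\le4$.

The number of chosen lines containing a given point is binomially distributed,
with mean at least $(|S|-1)q\ge cp$. By Chebyshev's inequality it is less than
$cp/2$ with probability at most $4/(cp)$. So, with probability at least $2/3$,
at most $12p^8/c$ points lie on fewer than $cp/2$ lines.

Fix a choice for which both events occur. Obtain $I$ from $S$ by deleting one
$y$ from each cycle of length at most $8$. Then (2) holds, and
$N\ge2cm-9p^8\ge cm$. At most $9p^9$ incidences have been deleted, so at most
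$36p^8/c$ points lose more than $cp/4$ lines. Hence all but $48p^8/c$ points
satisfy $|I(x)|\ge cp/4$. For large $p$ we have $cp/4\ge3R^2$ and
$48p^8/c\le m/r$, which gives (3).
\end{proof}

We fix such a configuration. Let $E_y\in\Mat_I(\Z)$ be the diagonal matrix unit
at $y\in I$.

\begin{lemma}\label{lem:interp}
There are column vectors $w_x\in\{0,\dots,p-1\}^I$, for $x\in\F_p^9$, such that
for every $y\in I$ the matrix
\[
 K_y=\frac1p\Bigl(E_y+\sum_{x\in\ell_y}w_xw_x^T\Bigr)
\]
has integer entries. These entries lie between $0$ and $p^2$.
\end{lemma}

\begin{proof}
For $z\in I$ let $f_z\in\F_p[t_1,\dots,t_9]$ be the product of one-variable
Lagrange polynomials which is $1$ at $z$ and $0$ on the rest of $S$. Its total
degree is at most $9s$. Let $w_x$ be the lift of $(f_z(x))_{z\in I}$ to
$\{0,\dots,p-1\}^I$.

The restriction of $f_zf_{z'}$ to an affine line has degree at most
$18s\le p-2$. Since $\sum_{t\in\F_p}t^j=0$ for $0\le j\le p-2$, its values on
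that line sum to zero. For the line $\ell_y\cup\{y\}$ this gives
\[
 \delta_{zy}\delta_{z'y}+\sum_{x\in\ell_y}f_z(x)f_{z'}(x)=0\quad\text{in }\F_p .
\]
Thus $K_y$ is integral. Its entries are non-negative and at most
$(1+(p-1)^3)/p\le p^2$.
\end{proof}

\subsubsection*{The triangle complex}

Every integer $D\ge R^2-R$ is a non-negative integral combination of $R$ and
$R+1$. Hence every $D\ge3R^2$ can be written as $Rh+(R+1)h'$ with $h,h'\ge R$.
For each good point $x$ we can therefore partition $I(x)$ into two
\emph{blocks}, and choose for each block $\mathcal B$ an identification of sets
\[
 \mathcal B=\Z/k_{\mathcal B}\times\Z/l_{\mathcal B},\qquad
 k_{\mathcal B},\,l_{\mathcal B}\ge R .
\]
Each block is regarded as labelled by its point $x(\mathcal B)$.

\begin{definition}
In what follows, $1\le u\le R$ and $1\le v\le r$. The complex $X$ has vertices
$U_u$, $V_v$ and $W_{\mathcal B}$, and oriented edges
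\begin{align*}
 e_{y,u,v}&\colon U_u\to V_v &&(y\in I),\\
 a_{\mathcal B,u,i}&\colon U_u\to W_{\mathcal B} &&(i\in\Z/k_{\mathcal B}),\\
 b_{\mathcal B,v,j}&\colon W_{\mathcal B}\to V_v &&(j\in\Z/l_{\mathcal B}).
\end{align*}
For each block $\mathcal B$, each $y=(i,j)\in\mathcal B$ and each $u,v$ we
attach a triangle which imposes the relation
\begin{equation}\label{eq:triangle}
 e_{y,u,v}=a_{\mathcal B,u,i+v}\;b_{\mathcal B,v,j+u}.
\end{equation}
Each triangle is the hyperbolic triangle with angle $\pi/2$ at
$W_{\mathcal B}$ and angles $\pi/5$ at $U_u$ and $V_v$. All $e$-edges have the
length of its hypotenuse.

The complex $X$ is finite and connected. We set $G=\pi_1(X)$. After choosing a
maximal tree, we regard the oriented edges as elements of $G$, so that
\eqref{eq:triangle} holds in $G$.
\end{definition}

\begin{lemma}\label{lem:geom}
The complex $X$ satisfies the hypothesis of Theorem \ref{theo:link}. Fix
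$y\in I$, and let $X_y$ be the complete bipartite graph formed by the edges
$e_{y,u,v}$. Then no closed non-backtracking edge path of positive length in
$X_y$ is null-homotopic in $X$.
\end{lemma}

\begin{proof}
For fixed $u,v$ the map $(i,j)\mapsto(i+v,j+u)$ is a bijection of $\mathcal B$.
So the link of $W_{\mathcal B}$ is the complete bipartite graph on the
$a$-edges and the $b$-edges at this vertex, without multiple edges. Its
embedded loops have length at least $4\cdot\pi/2$.

The link of $U_u$ has vertices $e_{y,u,v}$ and $a_{\mathcal B,u,i}$, and one
edge for each triple $(\mathcal B,y,v)$ with $y\in\mathcal B$. Map it to the
incidence graph by
\[
 e_{y,u,v}\mapsto y,\qquad a_{\mathcal B,u,i}\mapsto x(\mathcal B).
\]
We claim that this map is locally injective. The link edges at $e_{y,u,v}$
correspond to the blocks containing $y$, and these belong to different points.
The link edges at $a_{\mathcal B,u,i'}$ correspond to the pairs $(y,v)$ with
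$y=(i,j)\in\mathcal B$ and $i+v=i'$ in $\Z/k_{\mathcal B}$. Here $y$ determines
$v$, because $1\le v\le r\le k_{\mathcal B}$. This proves the claim.

Now take a non-backtracking path of positive length in the link whose endpoints
have the same image. Its image is a closed non-backtracking path in the
incidence graph, and so contains a cycle. By Lemma \ref{lem:lines} the path has
at least $10$ edges, and hence length at least $2\pi$. This applies to embedded
loops. It also shows that $e_{y,u,v}$ and $e_{y,u,v'}$ have distance at least
$2\pi$ in the link when $v\ne v'$.

The same argument applies at $V_v$, using $1\le u\le R\le l_{\mathcal B}$. This
verifies the link condition, and the assertion about $X_y$ follows from the
last part of Theorem \ref{theo:link}.
\end{proof}

\subsubsection*{The line matrices}

For $y\in I$ define
\[
 Y_y=(e_{y,u,v})_{u,v}\in\Mat_{R\times r}(\Z[G]).
\]
Each of these matrices is bounded below, while their sum over a block factors
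through $l^2(G)$.

\begin{lemma}\label{lem:Y}
Put $\kappa=\sqrt{r+1}-\sqrt r>0$. For $y\in I$ and $\xi\in l^2(G)^r$,
\[
 \kappa\norm\xi\le\norm{Y_y\xi}\le R\norm\xi .
\]
\end{lemma}

\begin{proof}
The operator $Y_y$ is the incidence operator of the bipartite graph which joins
$(v,g)$ to $(u,e_{y,u,v}\,g)$, for $g\in G$. The vertices $(v,g)$ have degree
$R$, and the others have degree $r$. A cycle in this graph would give a
relation
\[
 e_{y,u_k,v_k}^{-1}e_{y,u_k,v_{k-1}}\cdots e_{y,u_1,v_1}^{-1}e_{y,u_1,v_0}=1
\]
with $v_k=v_0$, in which consecutive $u$'s and consecutive $v$'s are distinct.
This contradicts Lemma \ref{lem:geom}. So the graph is a forest, and Lemma
\ref{lem:forest} applies.
\end{proof}

\begin{lemma}\label{lem:outer}
For a block $\mathcal B$, let $\alpha_{\mathcal B}\in\Mat_{R\times1}(\Z[G])$ and
$\beta_{\mathcal B}\in\Mat_{1\times r}(\Z[G])$ have the entries
$\sum_i a_{\mathcal B,u,i}$ and $\sum_j b_{\mathcal B,v,j}$, respectively. Then
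\[
 \sum_{y\in\mathcal B}Y_y=\alpha_{\mathcal B}\beta_{\mathcal B},\qquad
 \norm{\beta_{\mathcal B}}^2\le rN^2 .
\]
\end{lemma}

\begin{proof}
Sum \eqref{eq:triangle} over $(i,j)\in\mathcal B$ and shift the two indices.
For the estimate, note that each of the $r$ entries of $\beta_{\mathcal B}$ is
a sum of $l_{\mathcal B}\le N$ group elements.
\end{proof}

\subsubsection*{Division by $p$}

\begin{proof}[Proof of Theorem \ref{theo:main}]
The assertions about $G$ follow from Lemma \ref{lem:geom} and Theorem
\ref{theo:link}. Put $n=Nr$. By Lemma \ref{lem:lines},
\begin{equation}\label{eq:n}
 n\ge crm=300\,m .
\end{equation}
Consider the $NR\times n$ matrices
\[
 Y=\sum_{y\in I}E_y\otimes Y_y,\qquad C=\sum_{y\in I}K_y\otimes Y_y .
\]
By Lemma \ref{lem:interp}, both have entries in $\Z[G]$. The matrix $Y$ is the
direct sum of the $Y_y$, so it satisfies the two estimates of Lemma
\ref{lem:Y}. Exchanging the sums over lines and over points gives
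\[
 pC=Y+\sum_{x\in\F_p^9}w_xw_x^T\otimes Z_x,\qquad
 \text{where } Z_x=\sum_{y\in I(x)}Y_y .
\]
If $x$ is good, then by Lemma \ref{lem:outer} its summand equals
\[
 \sum_{x(\mathcal B)=x}(w_x\otimes\alpha_{\mathcal B})
 (w_x^T\otimes\beta_{\mathcal B}).
\]
If $x$ is bad, we write its summand as $(w_x\otimes Z_x)(w_x^T\otimes1_r)$.

Let $F$ be the matrix over $\Z[G]$ obtained by stacking all the right-hand
factors. It has one row $w_{x(\mathcal B)}^T\otimes\beta_{\mathcal B}$ for each
block, and $r$ rows for each bad point. So it has at most $2m+r\cdot m/r=3m$
rows. Placing the left-hand factors side by side gives a matrix $L$ over
$\Z[G]$ with
\begin{equation}\label{eq:key}
 pC=Y+LF .
\end{equation}
We define
\[
 B=\begin{pmatrix}C\\F\end{pmatrix},\qquad A=B^*B=C^*C+F^*F .
\]

First, $A$ is invertible. Indeed, \eqref{eq:key} gives
\[
 \kappa\norm\xi\le\norm{Y\xi}\le p\norm{C\xi}+\norm L\,\norm{F\xi}
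 \le(p+\norm L)\,\norm{B\xi}.
\]
Thus the spectrum of $A$ is bounded away from $0$. It follows that $A$ is
invertible in $\Mat_n(C^*_r(G))$ and that $\fk_G(A)>0$.

Secondly, most of the spectrum of $A$ is small. By \eqref{eq:n},
\[
 \dim_G\ker F\ge n-3m\ge0.99\,n .
\]
For $\xi\in\ker F$, equation \eqref{eq:key} reads $C\xi=Y\xi/p$. As $p\ge R^2$,
\[
 \langle A\xi,\xi\rangle=p^{-2}\norm{Y\xi}^2\le R^2p^{-2}\norm\xi^2
 \le p^{-1}\norm\xi^2 .
\]
Lemma \ref{lem:minmax} and the invertibility of $A$ give
$\mu_A((0,1/p])\ge0.99\,n$.

Thirdly, we bound the norm, using $N\le p^9$. By Lemma \ref{lem:interp},
$\norm{K_y}\le Np^2\le p^{11}$. Hence $\norm C\le N\cdot p^{11}R\le Rp^{20}$.
Also $\norm{w_x}^2\le Np^2\le p^{11}$. By Lemma \ref{lem:outer}, each row of
$F$ has squared norm at most $p^{11}\cdot rN^2\le rp^{29}$. Hence
$\norm F^2\le3rp^{38}$, and for large $p$
\[
 \norm A\le R^2p^{40}+3rp^{38}\le p^{41}.
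\]

Combining the last two steps, we obtain
\[
 \log\fk_G(A)\le-0.99\,n\log p+0.01\,n\cdot41\log p=-0.58\,n\log p .\qedhere
\]
\end{proof}

\section{Consequences and inheritance properties of the counterexample}
\label{sec:cons}

In this section we fix $G$, $n$, $B$ and $A$ as in Theorem \ref{theo:main}, and
write $\delta=\fk_G(A)\in(0,1)$.

\begin{lemma}\label{lem:over}
Every group $\Gamma$ containing $G$ violates the determinant conjecture.
\end{lemma}

\begin{proof}
The moments $\tr_G(A^k)$ are sums of coefficients of the identity element. They
are the same over $\Gamma$ as over $G$, and hence so is the spectral measure.
\end{proof}

\begin{proposition}\label{prop:chain}
Let $G\le\Gamma$, and let $\Gamma_1\ge\Gamma_2\ge\cdots$ be normal subgroups of
$\Gamma$ with trivial intersection. Let $B[i]$ be the image of $B$ over
$\Z[\Gamma/\Gamma_i]$, and put $A[i]=B[i]^*B[i]$. Then
\[
 \limsup_{i\to\infty}\fk_{\Gamma/\Gamma_i}(A[i])\le\delta<1 .
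\]
\end{proposition}

\begin{proof}
The norms of the $A[i]$ are bounded by the sum of the absolute values of the
coefficients of $A$. For each $k$, the $k$-th moments of $\mu_{A[i]}$ and
$\mu_A$ agree for all large $i$. Hence $\mu_{A[i]}$ converges weakly to
$\mu_A$.

Choose $0<\varepsilon<1$ such that $\mu_A$ is supported in
$[\varepsilon,\infty)$. Put $\varphi(\lambda)=\log\lambda$ for
$\lambda\ge\varepsilon$, and
$\varphi(\lambda)=(\lambda/\varepsilon)\log\varepsilon$ for
$0\le\lambda\le\varepsilon$. This function is continuous, vanishes at $0$, and
dominates $\log$ on $(0,\infty)$. Therefore
\[
 \log\fk_{\Gamma/\Gamma_i}(A[i])\le\int\varphi\,d\mu_{A[i]}
 \longrightarrow\int\varphi\,d\mu_A=\log\delta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:cons}]
Part \ref{it:chain} is Lemma \ref{lem:over} together with Proposition
\ref{prop:chain}.

For \ref{it:dense}, let $j,k\ge1$ be integers. The block sum $A^k\oplus(j)$ is
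positive, is invertible over $C^*_r(G)$, and has determinant $j\delta^k$. These
numbers are dense in $(0,\infty)$, because $\delta^k\to0$.

For \ref{it:quot} we use Osin's theorem \cite[Theorem 2.4]{Osin}, in the
following special case. Let $\Lambda$ be torsion-free and hyperbolic relative
to a subgroup $P$. Let $H\le\Lambda$ contain two non-commensurable hyperbolic
elements whose maximal elementary subgroups intersect trivially. Then for every
finite $T\subset\Lambda$ there is an epimorphism
$\eta\colon\Lambda\to\bar\Lambda$ such that
\begin{itemize}
\item $\eta$ is injective on $P$, and $\eta(T)\subset\eta(H)$;
\item $\bar\Lambda$ is torsion-free and hyperbolic relative to $\eta(P)$.
\end{itemize}
Given a non-elementary torsion-free hyperbolic group $H$, take $\Lambda=H*G$
and $P=G$, and let $T$ be a finite generating set of $G$. Any two
non-commensurable non-trivial elements of $H$ satisfy the hypothesis. Then
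$\bar\Lambda=\eta(H)$ is a torsion-free quotient of $H$ which contains $G$. It
is hyperbolic relative to a hyperbolic subgroup, and hence hyperbolic. Now
apply Lemma \ref{lem:over}.

For \ref{it:mfd} we use Davis' reflection group trick \cite[Section
11.1]{Davis}. It shows that the fundamental group of a finite aspherical
complex is a retract of the fundamental group of a closed aspherical manifold.
Apply this to $X$, and use Lemma \ref{lem:over}.
\end{proof}

Finally, we show that invertibility over $C^*_r(G)$ in Theorem \ref{theo:main}
cannot be improved to invertibility over $\Q[G]$.

\begin{proposition}\label{prop:FJ}
Let $H$ be a torsion-free hyperbolic group, and let $M\in\Mat_k(\Z[H])$ be
invertible over $\Q[H]$. Then $\fk_H(M^*M)^{1/2}$ is a positive integer.
\end{proposition}

\begin{proof}
By the $K$-theoretic Farrell--Jones conjecture for hyperbolic groups
\cite{BLR}, the group $K_1(\Q[H])$ is generated by the units $th$ with
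$t\in\Q^\times$ and $h\in H$. Let $\epsilon\colon\Q[H]\to\Q$ be the
augmentation. Both $M\mapsto\fk_H(M^*M)^{1/2}$ and
$M\mapsto|\det\epsilon(M)|$ define homomorphisms $K_1(\Q[H])\to(0,\infty)$, and
both send $th$ to $|t|$. So they coincide. For $M$ as in the statement,
$\det\epsilon(M)$ is a non-zero integer.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLR} A.~Bartels, W.~L\"uck and H.~Reich, \emph{The $K$-theoretic
Farrell--Jones conjecture for hyperbolic groups}, Invent. Math. 172 (2008),
29--70.

\bibitem{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive
curvature}, Springer, 1999.

\bibitem{Davis} M.~Davis, \emph{The geometry and topology of Coxeter groups},
Princeton University Press, 2008.

\bibitem{DLMSY} J.~Dodziuk, P.~Linnell, V.~Mathai, T.~Schick and S.~Yates,
\emph{Approximating $L^2$-invariants and the Atiyah conjecture}, Comm. Pure
Appl. Math. 56 (2003), 839--873.

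\bibitem{ES} G.~Elek and E.~Szab\'o, \emph{Hyperlinearity, essentially free
actions and $L^2$-invariants. The sofic property}, Math. Ann. 332 (2005),
421--441.

\bibitem{KLS} A.~Knebusch, P.~Linnell and T.~Schick, \emph{On the center-valued
Atiyah conjecture for $L^2$-Betti numbers}, arXiv:1605.09069.

\bibitem{Lueck94} W.~L\"uck, \emph{Approximating $L^2$-invariants by their
finite-dimensional analogues}, Geom. Funct. Anal. 4 (1994), 455--481.

\bibitem{Lueck02} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to
geometry and $K$-theory}, Springer, 2002.

\bibitem{Lehmer} W.~L\"uck, \emph{Lehmer's problem for arbitrary groups},
J. Topol. Anal. 14 (2022), 901--932.

\bibitem{MD} N.~Mghirbi and S.~Douglas, \emph{Group algebras that are domains
but embed in no division ring}, arXiv:2611.36189.

\bibitem{OAIdet} OpenAI, \emph{A counterexample to the group-ring determinant
conjecture}, preprint, 23 September 2026, github.com/openai/math.

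\bibitem{OAIhyp} OpenAI, \emph{A torsion-free hyperbolic group that is not
residually finite}, preprint, 23 September 2026, github.com/openai/math.

\bibitem{Osin} D.~Osin, \emph{Small cancellations over relatively hyperbolic
groups and embedding theorems}, Ann. of Math. 172 (2010), 1--39.

\bibitem{Schick} T.~Schick, \emph{$L^2$-determinant class and approximation of
$L^2$-Betti numbers}, Trans. Amer. Math. Soc. 353 (2001), 3247--3265.

\end{thebibliography}

\end{document}
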